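\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cliff}{\operatorname{Cliff}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dvol}{d\mathrm{vol}}
\newcommand{\defi}[1]{\textsf{#1}}

\begin{document}
\title{Ample Cones of Symmetric Products and the First Eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

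\begin{abstract}
Let $X$ be a complex curve of genus $g$ and let $X_d$ be its $d$-th symmetric product. In the plane spanned by the standard classes $x$ and $\theta$, the nef cone of $X_d$ has one known boundary ray, and the other is spanned by a class $\theta-t_dx$. We prove that $t_d\geq(\sqrt\gamma-\sqrt d)^2$ for $d\leq\gamma$, where $8\pi\gamma$ is the first eigenvalue of any conformal metric of area one on $X$. This strengthens the Yang--Yau bound for the gonality. It determines $t_d$ up to an absolute constant for every modular curve, for $d$ up to a fixed proportion of the genus. For a very general curve we show that $g-t_d\sim2\sqrt{gd}$ when $d\to\infty$ and $d/g\to0$. We also prove Mercat's conjecture up to a constant factor, uniformly in the rank, for modular curves of large genus.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex curve of genus $g\geq2$. For $d\geq2$, let $X_d$ be the variety of effective divisors of degree $d$ on $X$. There are two natural divisor classes on $X_d$. The first is the ample class $x$ of the divisors that contain a given point. The second is the pullback $\theta$ of the principal polarization of the Jacobian. When $X$ is very general, they span the real N\'eron--Severi space of $X_d$.

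In the plane spanned by $x$ and $\theta$, one boundary ray of the nef cone is spanned by $dg\,x-\theta$, see \cite{Pac}. The other is spanned by $\theta-t_d(X)x$, where
\[
t_d(X):=\sup\{t\in\RR:\theta-tx\text{ is nef on }X_d\}.
\]
We have $0\leq t_d(X)\leq g$, and $t_d(X)>0$ if and only if $d$ is less than the gonality $\gon(X)$. The problem of computing $t_d(X)$ below the gonality goes back to Kouvidakis \cite{Kou}. Most earlier work concerns the two extreme cases $d=2$ and $d=\gon(X)-1$.

In this paper, we estimate $t_d(X)$ in the range between these extremes. Our main result is stated in terms of the following invariant.

\begin{defn}
For a smooth conformal metric on $X$ with area form $m$ of total mass one, let $8\pi\gamma_m$ be the first nonzero eigenvalue of the Laplacian. We define $\gamma(X):=\sup_m\gamma_m$.
\end{defn}

\begin{thm}\label{T:main}
For every curve $X$ and every $d\leq\gamma(X)$, we have
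\[
t_d(X)\geq\big(\sqrt{\gamma(X)}-\sqrt d\big)^2.
\]
\end{thm}

The inequality $\gon(X)\geq\gamma(X)$ of Yang--Yau \cite{YY} and Li--Yau \cite{LY} says that $t_d(X)>0$ for $d<\gamma(X)$. Theorem \ref{T:main} makes this quantitative in the whole of that range. In Proposition \ref{P:upper} we give an upper bound of the same shape, with $g$ in place of $\gamma(X)$.

\subsection{Modular curves}
By a \defi{modular curve of index $\nu$}, we mean the compactified quotient of the upper half-plane by a congruence subgroup of index $\nu$ in $\operatorname{PSL}_2(\ZZ)$. Its genus satisfies $g-1<\nu/12$. Put $\lambda:=975/4096$.

\begin{thm}\label{T:modular}
Let $X$ be a modular curve of index $\nu$. For every $d\leq\lambda\nu/24$, we have
\[
\big(\sqrt{\lambda\nu/24}-\sqrt d\big)^2\leq t_d(X)<\nu/12+1.
\]
In particular, $\theta-\frac{\nu}{404}x$ is ample on $X_d$ for all $d\leq\nu/404$.
\end{thm}

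\subsection{Very general curves}
For a very general curve, a different argument gives a lower bound that matches the upper bound to second order.

\begin{thm}\label{T:general}
Let $X$ be a very general curve of genus $g$, and let $2\leq d\leq g/2$.
\begin{enumerate}
\item We have $t_d(X)\geq g+d-1-\sqrt{(d-1)(4g+d-1)}$ and
\[
t_d(X)=(\sqrt g-\sqrt d)^2+O\big(g^{1/2}d^{-1/6}+d^{3/2}g^{-1/2}\big).
\]
In particular, $g-t_d(X)\sim2\sqrt{gd}$ when $d\to\infty$ and $d/g\to0$.
\item If $g-1=k^2(d-1)$ for an integer $k\geq2$, then $t_d(X)\geq(k-1)^2(d-1)+1$ and
\[
t_d(X)=(\sqrt g-\sqrt d)^2+O\big(g^{1/2}d^{-1/6}\big).
\]
\end{enumerate}
\end{thm}

These results are asymptotic, and we do not find the exact value of $t_d(X)$. When $d/g$ tends to a number in $(0,1/2)$ that is not of the form $1/k^2$, our two bounds have different leading constants.

\subsection{Clifford indices}
Let $E$ be a vector bundle of rank $r$ and slope $\mu$ on a curve of genus $g\geq4$. Following \cite{LN}, let $\Cliff_r(X)$ be the minimum of $\mu-2(h^0(E)/r-1)$ over the semistable bundles $E$ of rank $r$ with $\mu\leq g-1$ and $h^0(E)\geq2r$. Direct sums show that $\Cliff_r(X)\leq\Cliff_1(X)$, and Mercat \cite{Mer} conjectured equality.

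The proof of Theorem \ref{T:general} uses curves on K3 surfaces. These violate Mercat's conjecture by an unbounded factor, since $\Cliff_r(X)=O(\sqrt g)$ for $r$ close to $\sqrt g$ \cite{FL}. We show that modular curves behave in the opposite way.

\begin{thm}\label{T:mercat}
There is a constant $\nu_0$ such that every modular curve $X$ of index $\nu\geq\nu_0$ satisfies
\[
\Cliff_r(X)\geq\lambda\nu/24-2\geq\lambda\Cliff_1(X)-2\qquad\text{for all }r\geq1.
\]
\end{thm}

\subsection{Examples}
Let $X$ be very general of genus $4d-3$. Theorem \ref{T:general}(2) gives $d\leq t_d(X)\leq d+O(d^{1/3})$. Next, let $X=X(p)$ for a large prime $p$, so that $\nu=p(p^2-1)/2$. Theorem \ref{T:modular} shows that $t_d(X)$ has order of magnitude $p^3$ for all $d\leq p(p^2-1)/808$.

For comparison, summing the pullbacks of a nef class on $X_2$ over all pairs of factors of $X^d$ gives
\[
t_d(X)\geq g+d-1-(d-1)\big(g+1-t_2(X)\big).
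\]
Since $t_2(X)\leq g-\sqrt g$ for every curve, this says nothing once $d\geq\sqrt g+1$.

\subsection{Motivation}
A point of degree $d$ on a curve over a number field gives a rational point of $X_d$, and its trace is a rational point of the Jacobian. The number $t_d(X)$ measures how much of the height of the point survives in the trace. Corollary \ref{C:heights} shows that on a modular curve a fixed proportion survives, up to an additive constant, for all degrees up to $\nu/404$.

\subsection{Related results}
For a very general curve, Kouvidakis \cite{Kou} proved that $t_2=g-\sqrt g$ when $g$ is a square. Ciliberto and Kouvidakis \cite{CK} deduced the same formula for all $g\geq10$ from Nagata's conjecture. Pacienza \cite{Pac} proved that $t_{g/2}=2$ for even $g$. Further nef classes on self-products are constructed by Fulger and Murayama \cite{FM}. Hwang and To \cite{HT} obtain positivity from the injectivity radius of the hyperbolic metric; Theorem \ref{T:main} needs no hypothesis on the local geometry.

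Abramovich \cite{Abr} and Zograf \cite{Zog} combined the Yang--Yau inequality with bounds towards Selberg's eigenvalue conjecture to study modular curves. Theorems \ref{T:modular} and \ref{T:mercat} extend the resulting gonality bound with no loss in the constant.

Our proof of Theorem \ref{T:main} uses the vortex equation \cite{Bra,KW}. Lemma \ref{L:class} is the formula for the K\"ahler class of the vortex moduli space due to Manton--Nasir \cite{MN} and Perutz \cite{Per}, and we include a derivation. The new step is to bound this K\"ahler form from above by a multiple of the form pulled back from the Jacobian.

The lower bounds in Theorem \ref{T:general} are a direct application of the work of Bayer and Macr\`i \cite{BM}. The case (2) corresponds to the Lagrangian fibrations of Markushevich \cite{Mar} and Sawon \cite{Saw}. Proposition \ref{P:BN} is a variant of inequalities of Bourguignon--Li--Yau \cite{BLY} and Arezzo--Ghigi--Loi \cite{AGL}.

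\subsection{Notation}
In a local holomorphic coordinate $z$ on $X$, we write $dA$ for Lebesgue measure and $m=\rho\,dA$. For a function or a section $f$, we put $|\nabla f|^2:=2(|\nabla_zf|^2+|\nabla_{\bar z}f|^2)$. An integral written without a measure is taken with respect to $dA$; all such integrals below are independent of the coordinate. Hermitian products are linear in the first variable. Implied constants are absolute.

\subsection{Overview of the Paper}
In \S\ref{S:sym}, we review symmetric products and prove the upper bound. In \S\ref{S:gap}, we prove an inequality for smooth sections of a line bundle of small curvature. In \S\ref{S:vortex}, we apply it to vortices and prove Theorem \ref{T:main}. In \S\ref{S:K3}, we treat very general curves. In \S\ref{S:modular}, we prove Theorem \ref{T:modular}, and in \S\ref{S:bundles} we prove Theorem \ref{T:mercat}.

\section{Symmetric Products}\label{S:sym}
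In this section, we recall some standard formulas from \cite[Chapter VIII]{ACGH} and bound $t_d(X)$ from above.

\subsection{Intersection numbers}
For $d\leq g$, we have $x^k\theta^{d-k}=g!/(g-d+k)!$. The divisor of nonreduced divisors has class $2\delta$, where
\begin{equation}\label{E:delta}
\delta=(g+d-1)x-\theta.
\end{equation}
On the curve $\{D+P:P\in X\}$, where $D$ is fixed of degree $d-1$, the classes $x$ and $\theta$ have degrees $1$ and $g$. Hence $t_d(X)\leq g$.

Let $B$ be a smooth projective curve with a morphism to $X_d$, and let $Z\subset B\times X$ be the pullback of the universal divisor. The K\"unneth decomposition of its class is
\begin{equation}\label{E:kunneth}
[Z]=d\,[B\times\mathrm{pt}]+(x\cdot B)\,[\mathrm{pt}\times X]+\eta,\qquad \eta\in H^1(B)\otimes H^1(X),\qquad\eta^2=-2\,\theta\cdot B.
\end{equation}
In particular, $Z^2=2d\,x\cdot B-2\,\theta\cdot B$.

\subsection{The upper bound}
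\begin{prop}\label{P:upper}
For every curve $X$ of genus $g$ and every $d\leq g$, we have
\[
t_d(X)\leq(\sqrt g-\sqrt d)^2+O(g^{1/2}d^{-1/6}).
\]
\end{prop}
\begin{proof}
The class $\theta-tx$ is ample for $t<t_d(X)$. Therefore $t_d(X)$ is at most the smallest root of
\[
(\theta-tx)^d=\sum_{k=0}^d\binom dk\frac{g!}{(g-d+k)!}(-t)^k=d!\,L_d^{(g-d)}(t),
\]
where $L_d^{(g-d)}$ is the Laguerre polynomial. By the three-term recurrence, its roots are the eigenvalues of a symmetric tridiagonal matrix. The diagonal entries are $2k+g-d+1$ for $0\leq k<d$, and the off-diagonal entries are $\sqrt{k(k+g-d)}$ for $1\leq k<d$.

Let $n:=\lfloor d^{1/3}\rfloor$ and consider the last $n$ rows and columns. There the diagonal entries are at most $g+d$, and the off-diagonal entries are at least $(1-n/d)\sqrt{gd}$. The vector whose last $n$ coordinates are $(-1)^i\sin(\pi i/(n+1))$, $1\leq i\leq n$, and whose other coordinates vanish, has Rayleigh quotient at most
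\[
g+d-2(1-n/d)\sqrt{gd}\,\cos\frac{\pi}{n+1}=(\sqrt g-\sqrt d)^2+O(g^{1/2}d^{-1/6}).\qedhere
\]
\end{proof}

\section{Line Bundles of Small Curvature}\label{S:gap}
In this section, we show that the spectral gap of $X$ passes to the $\bar\partial$-operator of a line bundle of small curvature. Fix an area form $m$ of mass one. Every Lipschitz function $f$ from $X$ to a Euclidean space satisfies
\begin{equation}\label{E:poincare}
\int|\nabla f|^2\geq8\pi\gamma_m\Var(f),\qquad\Var(f):=\int|f|^2m-\Big|\int f\,m\Big|^2.
\end{equation}

Let $L$ be a holomorphic line bundle on $X$ with a Hermitian metric, and let $\nabla$ be its Chern connection. Put $\kappa:=[\nabla_z,\nabla_{\bar z}]$, so that $\int\kappa=\pi\deg L$. Integration by parts gives
\begin{equation}\label{E:weitz}
\int|\nabla v|^2=4\int|\nabla_{\bar z}v|^2+2\int\kappa|v|^2
\end{equation}
for every smooth section $v$ of $L$.

\begin{lemma}\label{L:gap}
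Suppose that $\kappa\leq\pi\tau\rho$ for a real number $\tau$. Let $s\neq0$ be a holomorphic section of $L$, and let $v$ be a smooth section with $\int\langle v,s\rangle m=0$. Then
\[
\int|\nabla_{\bar z}v|^2\geq\pi(\gamma_m-\tau)\int|v|^2m.
\]
\end{lemma}
\begin{proof}
We may assume that $\int|s|^2m=\int|v|^2m=1$. Consider the section $w:=(s,v)$ of $L\oplus L$ and the Lipschitz function
\[
P:=\frac{1}{|w|}\big(|s|^2-|v|^2,\ 2\langle v,s\rangle\big)\colon X\to\RR\times\CC,
\]
extended by zero where $w=0$. We have $|P|=|w|$, and $P/|w|$ is the image of $w/|w|$ under the Hopf map $S^3\to S^2$. The Hopf map stretches lengths by a factor of at most $2$. At each point where $w\neq0$, compute in a unitary frame whose connection form vanishes at that point. This gives
\begin{equation}\label{E:hopf}
|\nabla P|^2+3\big|\nabla|w|\big|^2\leq4|\nabla w|^2.
\end{equation}
On the zero set of $w$, the left side vanishes almost everywhere.

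Let $a:=\int|w|\,m$ and $a':=|\int P\,m|$. Then $\Var(|w|)=2-a^2$ and $\Var(P)=2-a'^2$. Since $s$ and $v$ are orthonormal, we have $\int|w|P\,m=0$. The covariance of $|w|$ and $P$ therefore has norm $aa'$. The Cauchy--Schwarz inequality gives $a^2a'^2\leq(2-a^2)(2-a'^2)$, that is, $\Var(|w|)+\Var(P)\geq2$.

By \eqref{E:poincare} and \eqref{E:hopf}, we obtain $\int|\nabla w|^2\geq4\pi\gamma_m$. On the other hand, \eqref{E:weitz} gives $\int|\nabla w|^2\leq4\int|\nabla_{\bar z}v|^2+4\pi\tau$.
\end{proof}

\section{Families of Vortices}\label{S:vortex}
In this section, we prove Theorem \ref{T:main}. Fix an area form $m$ of mass one and a real number $\tau$ with $d<\tau<\gamma_m$. Let $B$ and $Z$ be as in \S\ref{S:sym}, and let $s$ be the canonical section of $\OO(Z)$. Its restriction to each fibre $\{b\}\times X$ is nonzero.

\subsection{Two metrics}
We also write $b$ for a local coordinate on $B$. For a Hermitian metric on $\OO(Z)$, we denote the components of the curvature by
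\[
\kappa:=[\nabla_z,\nabla_{\bar z}],\qquad\alpha:=[\nabla_b,\nabla_{\bar z}],\qquad\sigma:=[\nabla_b,\nabla_{\bar b}].
\]
They are $-\partial_z\partial_{\bar z}$, $-\partial_b\partial_{\bar z}$ and $-\partial_b\partial_{\bar b}$ applied to the logarithm of the squared norm of a holomorphic frame. In particular, $\partial_z\alpha=\partial_b\kappa$. We write $\int_B$ for integration against Lebesgue measure in $b$, and $\int$ for integration along the fibre $X$. Integrating the Chern form against $m$ and against itself gives
\begin{equation}\label{E:chern}
\int_B\int\sigma\,m=\pi\,x\cdot B,\qquad\int_B\int(\sigma\kappa-|\alpha|^2)=\frac{\pi^2}2Z^2=\pi^2(d\,x\cdot B-\theta\cdot B).
\end{equation}

The class $\eta$ in \eqref{E:kunneth} has type $(1,1)$. By the $\partial\bar\partial$-lemma, there is a metric $|\cdot|_0$ on $\OO(Z)$ whose Chern form is the sum of $d\cdot m$, a form pulled back from $B$, and the harmonic representative of $\eta$. Its curvature components satisfy $\kappa_0=\pi d\rho$ and, by \eqref{E:kunneth},
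\begin{equation}\label{E:theta}
\int_B\int|\alpha_0|^2=\pi^2\,\theta\cdot B.
\end{equation}

\begin{lemma}\label{L:vortex}
There is a smooth real function $\psi$ on $B\times X$ such that the metric $|\cdot|^2:=e^\psi|\cdot|_0^2$ satisfies
\begin{equation}\label{E:vortex}
\kappa=\pi\tau\rho\,(1-|s|^2).
\end{equation}
For this metric, we have $|s|\leq1$.
\end{lemma}
\begin{proof}
On each fibre, \eqref{E:vortex} is the equation
\[
-\partial_z\partial_{\bar z}\psi+\pi\tau\rho\,|s|_0^2e^\psi=\pi(\tau-d)\rho.
\]
Here $\tau-d>0$, and $|s|_0^2$ is nonnegative and not identically zero. By the theorem of Kazdan and Warner \cite{KW}, in the form used in \cite{Bra}, such an equation has a unique smooth solution. The linearized operator $-\partial_z\partial_{\bar z}+\pi\tau\rho|s|^2$ is positive, and hence invertible. The solution therefore depends smoothly on $b$.

At a point where $|s|$ is maximal on a fibre, we have $-\kappa=\partial_z\partial_{\bar z}\log|s|^2\leq0$. By \eqref{E:vortex}, this maximum is at most $1$.
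\end{proof}

From now on, norms, covariant derivatives and the functions $\kappa,\alpha,\sigma$ refer to this metric. Put $u:=\nabla_bs$. Since $s$ is holomorphic, we have
\begin{equation}\label{E:u}
\nabla_{\bar z}u=-\alpha s,\qquad\partial_b|s|^2=\langle u,s\rangle,\qquad\partial_b\partial_{\bar b}|s|^2=|u|^2-\sigma|s|^2.
\end{equation}

\subsection{The energy of a deformation}
For fixed $b$ and a smooth function $\varphi\colon X\to\CC$, define
\[
Q_b(\varphi):=\int|\alpha-\partial_{\bar z}\varphi|^2+\pi\tau\int|u+\varphi s|^2m.
\]

\begin{lemma}\label{L:class}
We have $\int_BQ_b(0)=\pi^2\big(\theta+(\tau-d)x\big)\cdot B$.
\end{lemma}
\begin{proof}
Integrating \eqref{E:vortex} over a fibre gives $\int|s|^2m=1-d/\tau$, which is independent of $b$. By \eqref{E:u}, it follows that $\int\sigma|s|^2m=\int|u|^2m$. Hence
\[
\int\sigma\kappa=\pi\tau\int\sigma\,m-\pi\tau\int|u|^2m,
\]
and so $Q_b(0)=\pi\tau\int\sigma\,m-\int(\sigma\kappa-|\alpha|^2)$. The assertion follows from \eqref{E:chern}.
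\end{proof}

\begin{lemma}\label{L:min}
We have $Q_b(0)\leq Q_b(\varphi)$ for every $\varphi$.
\end{lemma}
\begin{proof}
After an integration by parts, the part of $Q_b(\varphi)$ that is linear in $\varphi$ becomes
\[
2\operatorname{Re}\int\big(\partial_z\alpha+\pi\tau\rho\langle u,s\rangle\big)\bar\varphi.
\]
It vanishes, because $\partial_z\alpha=\partial_b\kappa=-\pi\tau\rho\langle u,s\rangle$ by \eqref{E:vortex} and \eqref{E:u}. The quadratic part is nonnegative.
\end{proof}

\begin{prop}\label{P:compare}
For every $b$, we have $Q_b(0)\leq\dfrac{\gamma_m}{\gamma_m-\tau}\displaystyle\int|\alpha_0|^2$.
\end{prop}
\begin{proof}
Let $\varphi:=c-\partial_b\psi$, where the constant $c$ is chosen so that $v:=u+\varphi s$ satisfies $\int\langle v,s\rangle m=0$. Since $\alpha=\alpha_0-\partial_b\partial_{\bar z}\psi$, we have $\alpha-\partial_{\bar z}\varphi=\alpha_0$. By \eqref{E:u}, this gives $\nabla_{\bar z}v=-\alpha_0s$.

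We have $\kappa\leq\pi\tau\rho$ and $|s|\leq1$ by Lemma \ref{L:vortex}. Lemma \ref{L:gap} now gives
\[
\pi(\gamma_m-\tau)\int|v|^2m\leq\int|\alpha_0|^2|s|^2\leq\int|\alpha_0|^2.
\]
Therefore $Q_b(\varphi)\leq\big(1+\tau/(\gamma_m-\tau)\big)\int|\alpha_0|^2$, and we conclude by Lemma \ref{L:min}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The class $\theta$ is nef, so we may assume $d<\gamma(X)$. Choose $m$ with $d<\gamma_m$. We integrate Proposition \ref{P:compare} over $B$ and use Lemma \ref{L:class} and \eqref{E:theta}. This gives
\[
\theta\cdot B+(\tau-d)\,x\cdot B\leq\frac{\gamma_m}{\gamma_m-\tau}\,\theta\cdot B,
\]
or equivalently $\theta\cdot B\geq(1-d/\tau)(\gamma_m-\tau)\,x\cdot B$. For $\tau=\sqrt{d\gamma_m}$, the coefficient on the right is $(\sqrt{\gamma_m}-\sqrt d)^2$. Since $B$ can be the normalization of any curve in $X_d$, we obtain $t_d(X)\geq(\sqrt{\gamma_m}-\sqrt d)^2$. It remains to take the supremum over $m$.
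\end{proof}

\section{Very General Curves}\label{S:K3}
In this section, we prove Theorem \ref{T:general} by specializing to a curve on a K3 surface.

\subsection{The Hilbert scheme}
Let $S$ be a K3 surface whose Picard group is generated by an ample class $H$ with $H^2=2g-2$, and let $C\in|H|$ be a smooth curve. The N\'eron--Severi group of the Hilbert scheme $S^{[d]}$ is generated by the class $\widetilde H$ induced by $H$ and by half the class of the nonreduced locus, which we call $\widetilde\delta$. On $C_d\subset S^{[d]}$, these restrict to $(2g-2)x$ and $\delta$. By \eqref{E:delta}, the class
\[
D_y:=\frac{y}{2g-2}\widetilde H-\widetilde\delta
\]
restricts to $\theta-(g+d-1-y)x$. It is ample on $S^{[d]}$ for large $y$.

Put $e:=d-1$. The algebraic Mukai lattice consists of the triples $(r,cH,s)$ with $r,c,s\in\ZZ$, with quadratic form $(2g-2)c^2-2rs$. Let $\mathbf v:=(1,0,-e)$. The N\'eron--Severi group of $S^{[d]}$ is identified with $\mathbf v^\perp$ by $\widetilde H=(0,-H,0)$ and $\widetilde\delta=(-1,0,-e)$. Thus $D_y$ lies in the positive cone for $y>2\sqrt{(g-1)e}$.

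\begin{thm}[{\cite[Theorem 12.1]{BM}}]\label{T:BM}
Divide the closed positive cone by the hyperplanes orthogonal to the nonzero Mukai vectors $\mathbf a$ with $\mathbf a^2\geq-2$ and $0\leq(\mathbf a,\mathbf v)\leq\mathbf v^2/2$. The nef cone of $S^{[d]}$ is one of the resulting closed chambers.
\end{thm}

\begin{lemma}\label{L:walls}
The class $D_y$ is ample for $y>\sqrt{e(4g+e)}$. If $g-1=k^2e$ for an integer $k\geq2$, then it is ample for $y>2ke$.
\end{lemma}
\begin{proof}
In both ranges $D_y$ lies in the positive cone, so it suffices to show that it lies on none of the hyperplanes of Theorem \ref{T:BM}. Suppose that it is orthogonal to such a vector $\mathbf a=(r,cH,s)$. After replacing $\mathbf a$ by $-\mathbf a$ if necessary, we have
\[
re+s=|c|y,\qquad|re-s|\leq e,\qquad rs\leq c^2(g-1)+1.
\]
If $c=0$, the first two conditions force $\mathbf a=0$. Hence $|c|\geq1$, and
\[
c^2y^2=(re-s)^2+4ers\leq e^2+4e\big(c^2(g-1)+1\big)\leq c^2e(4g+e).
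\]
This proves the first assertion.

Now suppose $g-1=k^2e$ and put $n:=|c|k\geq2$, so that $rs\leq n^2e+1$. If $r\geq n+1$, then $s\geq ne$ and $rs\geq n^2e+ne$, which is impossible. If $r=n$, then $s\leq ne$ because $s$ is an integer. If $r\leq n-1$, then $s\leq(r+1)e\leq ne$. In the last two cases $re+s\leq2ne$, and so $y\leq2ke$.
\end{proof}

\subsection{Passing to a very general curve}
\begin{proof}[Proof of Theorem \ref{T:general}]
Ampleness of a rational class is an open condition in families. Hence $t_d(X)\geq t_d(C)$ for very general $X$. Restricting the classes of Lemma \ref{L:walls} to $C_d$ gives the lower bounds in (1) and (2).

We have $\sqrt{e(4g+e)}\leq2\sqrt{gd}+\frac14d^{3/2}g^{-1/2}$. In case (2), we have
\[
(k-1)^2e=(\sqrt{g-1}-\sqrt{d-1})^2\geq(\sqrt g-\sqrt d)^2.
\]
The asymptotic formulas now follow from Proposition \ref{P:upper}.
\end{proof}

\section{Modular Curves}\label{S:modular}
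In this section, we apply Theorem \ref{T:main} to a modular curve $X$ of index $\nu$. Let $Y\subset X$ be the complement of the cusps. It is a hyperbolic orbifold of area $\pi\nu/3$, and we write $\dvol$ for its area form. By the theorem of Kim and Sarnak \cite{KS}, the Laplacian of $Y$ has no nonzero spectrum below $\lambda=975/4096$. Thus every smooth function $f$ on $X$ satisfies
\begin{equation}\label{E:KS}
\int|\nabla f|^2\geq\lambda\inf_{c\in\CC}\int_Y|f-c|^2\dvol.
\end{equation}

\begin{lemma}\label{L:gamma}
We have $\gamma(X)\geq\lambda\nu/24$.
\end{lemma}
\begin{proof}
In a holomorphic coordinate on $X$, the density of $\dvol$ is positive and tends to infinity at the cusps and the elliptic points. For every $A<\pi\nu/3$, there is therefore a smooth area form $m$ of mass one on $X$ with $Am\leq\dvol$. By \eqref{E:KS}, we have $8\pi\gamma_m\geq\lambda A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:modular}]
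The lower bound follows from Theorem \ref{T:main} and Lemma \ref{L:gamma}. The upper bound follows from $t_d(X)\leq g$. For the last assertion, note that $\lambda/24>4/404$.
\end{proof}

The curve $X$ and its $j$-map are defined over $\overline\QQ$. Fix a cusp $\infty$. Let $h$ be the absolute logarithmic Weil height, and let $\hat h$ be the N\'eron--Tate height on the Jacobian attached to a symmetric theta divisor.

\begin{cor}\label{C:heights}
There is a constant $C(X)$ such that, for all $d\leq\nu/404$ and all $P_1,\ldots,P_d\in Y(\overline\QQ)$,
\[
\hat h\big(P_1+\cdots+P_d-d\,\infty\big)\geq\frac1{404}\sum_{i=1}^dh(j(P_i))-C(X).
\]
\end{cor}
\begin{proof}
The left side is a Weil height on $X_d$ for a divisor of class $\theta$. Since $j$ has degree $\nu$, the sum on the right is a Weil height for a divisor of class $\nu x$. The class $\theta-\frac\nu{404}x$ is ample (the proof of Theorem \ref{T:modular} also applies to $d=1$), so its height is bounded below.
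\end{proof}

\section{Vector Bundles on Modular Curves}\label{S:bundles}
In this section, we prove Theorem \ref{T:mercat}. The spectral gap handles bundles with few sections, and a local estimate excludes bundles with many.

Let $E$ be a semistable bundle of rank $r$ and slope $\mu$. Replacing $E$ by the direct sum of its Jordan--H\"older factors does not decrease $h^0(E)$, so we may assume in both propositions below that $E$ is polystable. By the theorem of Narasimhan and Seshadri \cite{NS}, for every area form $m$ of mass one the bundle $E$ then has a Hermitian metric with $[\nabla_z,\nabla_{\bar z}]=\pi\mu\rho\cdot\mathrm{id}$.

\subsection{A lower bound for the slope}
\begin{prop}\label{P:BN}
Let $X$ be any curve. If $h^0(E)>r$, then $\mu\geq2\gamma(X)\big(1-r/h^0(E)\big)$.
\end{prop}
\begin{proof}
Let $s_1,\ldots,s_n$ be a basis of $H^0(E)$ that is orthonormal with respect to $m$. Let $M$ be the matrix-valued function $(\langle s_i,s_j\rangle)_{i,j}$, and put $F:=\tr M^2$. The mean of $M$ is the identity matrix, so $\Var(M)=\int F\,m-n$. At each point $M$ has rank at most $r$. Hence $F\geq(\tr M)^2/r$ and $\int F\,m\geq n^2/r$.

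Consider the self-adjoint endomorphism $T:=\sum_is_i\otimes s_i^*$ of $E$. It satisfies $\tr T^2=F$ and
\[
\nabla_{\bar z}\nabla_zT=\sum_i\nabla_zs_i\otimes(\nabla_zs_i)^*-\pi\mu\rho\,T.
\]
We multiply by $T$, take the trace and integrate by parts to obtain
\[
\sum_{i,j}\int|\langle\nabla_zs_i,s_j\rangle|^2=\pi\mu\int F\,m-\int|\nabla_zT|^2.
\]
The left side is $\int|\partial_zM|^2=\frac14\int|\nabla M|^2$. By \eqref{E:poincare}, we get $2\gamma_m(\int F\,m-n)\leq\mu\int F\,m$. Therefore $\mu\geq2\gamma_m(1-r/n)$.
\end{proof}

\subsection{An upper bound for the number of sections}
We use the Benjamini--Schramm convergence of congruence orbifolds \cite[Theorem A]{FR}. It states that, for fixed $R$, the set $Y_{<R}$ of points of $Y$ with injectivity radius less than $R$ has area $o(\nu)$ as $\nu\to\infty$.

\begin{prop}\label{P:few}
For every $\varepsilon>0$, the following holds on all modular curves of sufficiently large index $\nu$. If $E$ is semistable of rank $r$ and slope $\mu\leq g-1$, then $h^0(E)\leq2\varepsilon\nu r$.
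\end{prop}
\begin{proof}
Twisting $E$ down by $\lceil\varepsilon\nu\rceil$ points decreases $h^0(E)$ by at most $\lceil\varepsilon\nu\rceil r$. Bundles of negative slope have no sections. It therefore suffices to prove that $h^0(E)/r=o(\nu)$, uniformly in $E$, when $w:=12\mu/\nu$ lies in $[0,1-12\varepsilon]$.

The line bundle $j^*\OO(1)$ of modular forms of weight $12$ has degree $\nu$. It carries the Petersson metric, and also a smooth metric with Chern form $\nu m$. Multiply the metric of $E$ by the $(\mu/\nu)$-th power of the ratio of the first to the second. The curvature of $E$ is now $\frac w{4y^2}\cdot\mathrm{id}$ on the upper half-plane, where $y$ is the imaginary part. Hence there is a holomorphic frame on the upper half-plane in which $|s|^2=y^w|f|^2$, where $f$ is the coordinate vector of $s$. The same holds on the disc $y>1$ around a cusp normalized to have width one, with $f$ holomorphic at the cusp. Since $w<1$, all global sections are square integrable. Define
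\[
\beta(z):=\sup_{0\neq s\in H^0(E)}\frac{|s(z)|^2}{\int_Y|s|^2\dvol}.
\]
The evaluation map at $z$ has rank at most $r$, so $h^0(E)\leq r\int_Y\beta\,\dvol$.

Let $U:=\sinh^2(R/2)$. In the disc model centred at $z$, the mean value inequality for $|f|^2$ gives
\[
\int_{B(z,R)}|s|^2\dvol\geq4\pi|s(z)|^2\int_0^U(1+t)^{-w}dt\geq4\pi\log(1+U)\,|s(z)|^2.
\]
For $R\geq1$, we conclude that $\beta\ll1/R$ outside $Y_{<R}$.

Outside the cusp neighbourhoods $y>2$, the Margulis lemma shows that a ball of small absolute radius maps to $Y$ with bounded multiplicity; here we use that elliptic elements have order at most $3$ and that closed geodesics have length greater than $1$. The same inequality gives $\beta\ll1$ there. Inside a cusp neighbourhood, the maximum principle for $f$ then gives $\beta\ll y^w$, so the integral of $\beta$ over the neighbourhood is $O(1/\varepsilon)$. These neighbourhoods are disjoint, have area $1/2$ and lie in $Y_{<R}$. Altogether,
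\[
h^0(E)/r\ll\nu/R+(1+\varepsilon^{-1})\operatorname{area}(Y_{<R}).
\]
We let $\nu\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mercat}]
Put $\gamma_0:=\lambda\nu/24$. Let $E$ be a bundle that contributes to $\Cliff_r(X)$, and let $k:=h^0(E)/r$. By Proposition \ref{P:few}, we have $2\leq k\leq\gamma_0/2$ once $\nu$ is large. Proposition \ref{P:BN} and Lemma \ref{L:gamma} give
\[
\mu-2(k-1)\geq2\gamma_0(1-1/k)-2(k-1).
\]
The right side is a concave function of $k$, and it equals $\gamma_0-2$ at both $k=2$ and $k=\gamma_0/2$. Hence $\Cliff_r(X)\geq\gamma_0-2$. The second inequality of the theorem follows from $\Cliff_1(X)\leq(g-1)/2<\nu/24$.
\end{proof}

\begin{thebibliography}{ACGH}
\bibitem[Abr]{Abr} D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no.~20.
\bibitem[ACGH]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of algebraic curves, I}, Springer, 1985.
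\bibitem[AGL]{AGL} C.~Arezzo, A.~Ghigi and A.~Loi, \emph{Stable bundles and the first eigenvalue of the Laplacian}, J. Geom. Anal. \textbf{17} (2007).
\bibitem[BM]{BM} A.~Bayer and E.~Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. \textbf{198} (2014).
\bibitem[BLY]{BLY} J.-P.~Bourguignon, P.~Li and S.-T.~Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. \textbf{69} (1994).
\bibitem[Bra]{Bra} S.~Bradlow, \emph{Vortices in holomorphic line bundles over closed K\"ahler manifolds}, Comm. Math. Phys. \textbf{135} (1990).
\bibitem[CK]{CK} C.~Ciliberto and A.~Kouvidakis, \emph{On the symmetric product of a curve with general moduli}, Geom. Dedicata \textbf{78} (1999).
\bibitem[FL]{FL} S.~Feyzbakhsh and C.~Li, \emph{Higher rank Clifford indices of curves on a K3 surface}, Selecta Math. \textbf{27} (2021).
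\bibitem[FM]{FM} M.~Fulger and T.~Murayama, \emph{New constructions of nef classes on self-products of curves}, Math. Z. \textbf{302} (2022).
\bibitem[FR]{FR} M.~Fr\k{a}czyk and J.~Raimbault, \emph{Betti numbers of Shimura curves and arithmetic three-orbifolds}, Algebra Number Theory \textbf{13} (2019).
\bibitem[HT]{HT} J.-M.~Hwang and W.-K.~To, \emph{Injectivity radius and gonality of a compact Riemann surface}, Amer. J. Math. \textbf{134} (2012).
\bibitem[Kou]{Kou} A.~Kouvidakis, \emph{Divisors on symmetric products of curves}, Trans. Amer. Math. Soc. \textbf{337} (1993).
\bibitem[KS]{KS} H.~Kim and P.~Sarnak, Appendix 2 to H.~Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, J. Amer. Math. Soc. \textbf{16} (2003).
\bibitem[KW]{KW} J.~Kazdan and F.~Warner, \emph{Curvature functions for compact 2-manifolds}, Ann. of Math. \textbf{99} (1974).
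\bibitem[LN]{LN} H.~Lange and P.~Newstead, \emph{Clifford indices for vector bundles on curves}, in Affine flag manifolds and principal bundles, Birkh\"auser, 2010.
\bibitem[LY]{LY} P.~Li and S.-T.~Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982).
\bibitem[Mar]{Mar} D.~Markushevich, \emph{Rational Lagrangian fibrations on punctual Hilbert schemes of K3 surfaces}, Manuscripta Math. \textbf{120} (2006).
\bibitem[Mer]{Mer} V.~Mercat, \emph{Clifford's theorem and higher rank vector bundles}, Internat. J. Math. \textbf{13} (2002).
\bibitem[MN]{MN} N.~Manton and S.~Nasir, \emph{Volume of vortex moduli spaces}, Comm. Math. Phys. \textbf{199} (1999).
\bibitem[NS]{NS} M.~S.~Narasimhan and C.~S.~Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. \textbf{82} (1965).
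\bibitem[Pac]{Pac} G.~Pacienza, \emph{On the nef cone of symmetric products of a generic curve}, Amer. J. Math. \textbf{125} (2003).
\bibitem[Per]{Per} T.~Perutz, \emph{Symplectic fibrations and the abelian vortex equations}, Comm. Math. Phys. \textbf{278} (2008).
\bibitem[Saw]{Saw} J.~Sawon, \emph{Lagrangian fibrations on Hilbert schemes of points on K3 surfaces}, J. Algebraic Geom. \textbf{16} (2007).
\bibitem[YY]{YY} P.~Yang and S.-T.~Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{7} (1980).
\bibitem[Zog]{Zog} P.~Zograf, \emph{A spectral proof of Rademacher's conjecture for congruence subgroups of the modular group}, J. Reine Angew. Math. \textbf{414} (1991).
\end{thebibliography}
\end{document}
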